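\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\N{\mathbb{N}}
\def\d{\,\mathrm{d}}
\def\vep{\varepsilon}
\def\pa{\partial}
\DeclareMathOperator{\DIV}{div}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\Deg}{Deg}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Degenerate Points in the Thin Obstacle Problem]{On the Degenerate Set in the Thin Obstacle Problem:\\ Unique Continuation and Regularity for All Boundary Data}
\author{Claude}
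\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the thin obstacle problem with weight $|x_{n+1}|^a$ for $a\in[0,1)$. This includes the Signorini problem and the obstacle problem for $(-\Delta)^s$ with $s\le 1/2$. We prove, in every dimension $n\ge2$, that a generic smooth obstacle has the following property: the free boundary of \emph{every} solution, whatever its boundary data, is a smooth manifold outside a closed set of Hausdorff dimension zero. For no obstacle is the exceptional set always empty, and for analytic obstacles it can have dimension $n-1$.

The main new tool is a family of weighted positivity inequalities for the Riesz potential. They control the difference of two arbitrary solutions around an arbitrary point, with no information on the contact sets or on the blow-ups. They also show that two solutions that agree to infinite order at one point coincide.
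\end{abstract}

\maketitle

\section{Introduction}

The thin obstacle, or Signorini, problem describes a harmonic function that is constrained to lie above an obstacle on a hyperplane. It is the basic scalar model of unilateral contact, and its weighted version is the local form of the obstacle problem for the fractional Laplacian (see \cite{CS07,CSS08}).

Its free boundary consists of regular points, near which it is smooth, and degenerate points. The latter have been approached in two ways. The first is to take an arbitrary solution and to cover its degenerate points, or some of them, with manifolds, as in \cite{GP09,FoSp18,CSV20,FJ21}. These results cannot say that the degenerate set is small, because it may be as large as the whole free boundary. The second is to perturb the solution, and to show that the degenerate set is small for most boundary data, as in \cite{FR21,FT23,CC24}. These results say nothing about a given datum.

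Here we show that large degenerate sets are caused by the obstacle alone. Once a typical obstacle has been fixed, no boundary datum produces a degenerate set of positive dimension.

\subsection{The Thin Obstacle Problem}

Let $n\ge2$ and $a\in(-1,1)$, set $s:=\frac{1-a}{2}$, and write $X=(x,y)\in\R^n\times\R$. We identify $\R^n$ with the \emph{thin space} $\{y=0\}$. Let $B\subset\R^{n+1}$ be a ball centered on the thin space, and let $\varphi=\varphi(x)$ be smooth. A \emph{solution in $B$ with obstacle $\varphi$} is a function $u\in C(B)\cap W^{1,2}_{\rm loc}(B,|y|^a)$, even in $y$, such that
\begin{equation}\label{eq.TOP}
\left\{
\begin{array}{rcll}
u(x,0)&\ge&\varphi(x)&\text{on } B\cap\{y=0\}\\
L_au&\le&0&\text{in } B\\
L_au&=&0&\text{in } B\setminus\Lambda(u).
\end{array}\right.
\end{equation}
Here $L_au:=\DIV(|y|^a\nabla u)$, and $\Lambda(u):=\{x:u(x,0)=\varphi(x)\}$ is the \emph{contact set}. No boundary condition is imposed. The \emph{free boundary} $\Gamma(u)$ is the boundary of $\Lambda(u)$ relative to $B\cap\{y=0\}$. The \emph{flux} of $u$ is
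\[
g_u(x):=-d_s\lim_{y\downarrow0}y^a\pa_yu(x,y),
\]
where $d_s>0$ is such that the flux of the $a$-harmonic extension of a function $f$ is $(-\Delta)^sf$. The flux of a solution is non-negative and vanishes outside $\Lambda(u)$.

The case $a=0$ is the Signorini problem. A solution of the obstacle problem for $(-\Delta)^s$ in an open subset of $\R^n$, with any exterior datum, extends locally to a solution of \eqref{eq.TOP}. So our results apply to that problem too.

\subsection{Known Results}

\subsubsection{Regular Points}
By \cite{ACS08,CSS08}, at a free boundary point $u-\varphi$ either vanishes to order exactly $1+s$ or vanishes at least quadratically. The points of the first kind form a relatively open set $\Reg(u)\subset\Gamma(u)$, which is a $C^\infty$ manifold of dimension $n-1$ (see \cite{DS16,JN17,KRS19}). We call
\[
\Deg(u):=\Gamma(u)\setminus\Reg(u)
\]
the \emph{degenerate set}.

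\subsubsection{The Degenerate Set of an Arbitrary Solution}
The best understood degenerate points are the singular ones, where the blow-up is a polynomial. They lie on countably many $C^1$ manifolds of dimensions $0,\dots,n-1$ (see \cite{GP09,GR19,CSV20}). For analytic obstacles, Fern\'andez-Real and Jhaveri \cite{FJ21} improved $C^1$ to $C^2$ outside a lower dimensional set. Following Figalli and Serra \cite{FS19}, they did so by proving that Almgren's frequency is monotone on $u-p$, with $p$ the blow-up. Again for analytic obstacles, Focardi and Spadaro \cite{FoSp18,FoSp22} proved that $\Gamma(u)$ is rectifiable with locally finite $\mathcal H^{n-1}$ measure; see also \cite{FrSe24}.

The remaining degenerate points have not been classified. Already in $\R^3$ their frequencies need not be those of planar solutions \cite{FrSa25}, and they can be odd \cite{Fer26}. For obstacles that are only smooth there is no structure at all, since any compact set can be a contact set \cite{FR21}.

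\subsubsection{The Degenerate Set of Almost Every Solution}
Fern\'andez-Real and Ros-Oton \cite{FR21} proved that $\dim_{\mathcal H}\Deg(u)\le n-2$ for almost every member of a monotone family of solutions. This bound was lowered in \cite{FT23,CC24}, where it is shown that $\Deg(u)$ is generically empty if $n\le3$. For the classical obstacle problem, see \cite{FRS20,Kim26}.

\subsection{Main Results}

We give $C^\infty(\R^n)$ its usual Fr\'echet topology. Recall that a residual set is one that contains a countable intersection of open dense sets.

\begin{theorem}\label{thm.main}
Let $n\ge2$ and $a\in[0,1)$. There is a residual set $\mathscr G\subset C^\infty(\R^n)$ such that, for every $\varphi\in\mathscr G$ and every solution $u$ of \eqref{eq.TOP} with obstacle $\varphi$, in any ball,
\[
\dim_{\mathcal H}\Deg(u)=0.
\]
In particular, $\Gamma(u)$ is an $(n-1)$-dimensional $C^\infty$ manifold outside a relatively closed set of Hausdorff dimension zero.
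\end{theorem}

The proof gives more: locally, and along a sequence of radii $r\downarrow0$, the set $\Deg(u)$ is covered by $C|\log r|^{n+2}$ balls of radius $r$.

\begin{remark}\label{rem.sharp}
Neither the exceptional points nor the exceptional obstacles can be removed. Let $\Ext_a$ denote the even $a$-harmonic extension of an analytic function (see \cite[Section 5]{GR19}).
\begin{enumerate}[(i)]
\item Let $\varphi$ be any smooth obstacle, and let $x_1,\dots,x_L$ be distinct points of the unit ball of $\R^n$. Take a polynomial $P$ that is $C^2$-close to $\varphi+\prod_i|x-x_i|^2$ on that ball, with the same values and gradients at the points $x_i$. Then $u=\Ext_a(P)$ is a solution in $B_1$, and $\Deg(u)=\{x_1,\dots,x_L\}$.
\item If $\varphi$ is analytic, then $u=\Ext_a(\varphi)+x_n^2-\frac{y^2}{1+a}$ is a solution near the origin, and $\Deg(u)=\{x_n=0\}$ there. So $\mathscr G$ contains no analytic function.
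\end{enumerate}
\end{remark}

Our second result says that the thin obstacle problem, as a nonlinear equation, has the strong unique continuation property. No genericity is needed.

\begin{theorem}\label{thm.ucp}
Let $n\ge2$ and $a\in[0,1)$, and let $u$ and $v$ be solutions in a ball $B$ with the same obstacle. Suppose that, for some $X_\circ\in B$,
\[
\sup_{B_r(X_\circ)}|u-v|=O(r^k)\quad\text{as }r\downarrow0,\quad\text{for all }k\in\N.
\]
Then $u\equiv v$.
\end{theorem}

The point of Theorem~\ref{thm.ucp} is that $X_\circ$ may be any free boundary point. Formally, $u-v$ solves a fractional Schr\"odinger equation whose potential is infinite on $\Lambda(u)\cap\Lambda(v)$. The linear results of \cite{FF14,Rul15}, which require bounds on the potential, do not apply.

We leave two questions open. We do not know whether $\Deg(u)$ is discrete in Theorem~\ref{thm.main}. Also, our method does not cover $a<0$; for that range we prove only the weaker statement in Section~\ref{sec.final}.

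\subsection{Strategy of the Proof}

Let $u$ and $v$ be solutions with the same obstacle, and set $w=u-v$ and $\sigma=g_u-g_v$. On the thin space,
\begin{equation}\label{eq.sign}
w\,\sigma=-(u-\varphi)g_v-(v-\varphi)g_u\le0.
\end{equation}
In \cite{FJ21}, this sign leads to a frequency formula because $v$ is a homogeneous polynomial. For general $v$, the derivative of the frequency contains terms with no sign. We show that \eqref{eq.sign} alone suffices to control $w$. Let $I=(-\Delta)^{-s}$, and let $I_m\sigma$ be $I\sigma$ minus its Taylor polynomial of degree $m-1$ at the origin. We prove that, if $s\le1/2$ and $\sigma$ has compact support in $\R^n\setminus\{0\}$, then
\begin{equation}\label{eq.pos}
\int_{\R^n}\frac{\sigma\,I_m\sigma}{|x|^{2m+n-1}}\d x\ge0\quad\text{for every integer }m\ge2.
\end{equation}
Theorem~\ref{thm.ucp} follows from a quantitative form of \eqref{eq.pos}, by letting $m\to\infty$.

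Theorem~\ref{thm.main} uses $m=2$. With it we show that being degenerate at a given point imposes $n+1$ conditions on the obstacle, one for each coefficient of an affine function. The point has $n$ degrees of freedom, so one condition remains. The conditions at distant points are independent. Hence, under a random perturbation of the obstacle, and at resolution $\vep$, having $L$ degenerate points has probability at most $\vep^{cL}$. On the other hand, we show that at this resolution there are only $\exp(C|\log\vep|^{n+2})$ different boundary data. For $L$ of size $|\log\vep|^{n+2}$, we can therefore sum over all of them.

Several ingredients have precedents. Riesz kernels with a Taylor polynomial removed are classical in unique continuation \cite{JK85}. The positivity of $(-\Delta)^s$ with its fundamental solution as a weight, a notion due to Maz'ya, was studied in \cite{Eil00}. The frequency gaps of \cite{FrSa25} can be read as a statement on the sign of our symbol $b_k(\lambda)$ for $k=0$ and real $\lambda$. The linearization in Section~\ref{sec.trans} is in the spirit of \cite{Mig76}, and the counting of boundary data adapts an iteration used for linear equations in \cite{BH03}.

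\subsection{Notation}

We write $B_r(X_\circ)$ and $B_r^*(x_\circ)$ for balls in $\R^{n+1}$ and $\R^n$, and omit the center when it is the origin. We set
\[
\beta:=n-2s>0,\qquad K(X):=c_{n,s}|X|^{-\beta},\qquad \bar K(X):=\min\{1,|X|^{-\beta}\},
\]
with $c_{n,s}$ such that $I\sigma=K*\sigma$ on $\R^n$. The same convolution defines the $a$-harmonic extension of $I\sigma$, whose flux is $\sigma$. The function $\bar K$ is super $a$-harmonic. Finally, $\Aff$ is the space of affine functions on $\R^n$, with the Euclidean norm of their $n+1$ coefficients.

\subsection{Structure of the Work}

Section~\ref{sec.prelim} collects known facts and counts the boundary data. In Section~\ref{sec.pos}, we prove \eqref{eq.pos} and its consequences. Section~\ref{sec.trans} treats one degenerate point. Theorems~\ref{thm.main} and \ref{thm.ucp} are proved in Section~\ref{sec.main}, and Section~\ref{sec.final} discusses $a<0$. Until then, $a\in[0,1)$, that is, $s\in(0,\frac12]$.

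\section{Preliminary Results}\label{sec.prelim}

\subsection{Known Facts}

We use the following results.

\begin{enumerate}[(F1)]
\item (\cite{CSS08}; see also \cite[Section 3]{FoSp22}.) Let $u$ be a solution in $B_1$, and let $S:=\|u\|_{L^\infty(B_1)}+\|\varphi\|_{C^3(B_1^*)}$. For some $\alpha>0$, the $C^\alpha$ norms of $u$ and $\nabla_xu$ in $B_{1/2}$, and of $g_u$ in $B_{1/2}^*$, are at most $CS$. Thus, bounded solutions whose obstacles converge in $C^3$ converge to a solution along a subsequence, locally uniformly and locally in energy. Their fluxes converge locally uniformly.
\item (\cite[Section 6]{CSS08}.) If in addition $X_\circ\in\Deg(u)\cap B_{1/2}$, then $|u(x,y)-\varphi(x)|\le CS|X-X_\circ|^2$ in $B_1$.
\item (\cite{CSS08,GR19}.) Let $\varphi\equiv0$ and $u\not\equiv0$. For $z$ in the thin space, set
\[
H(r,u,z):=\frac1{r^{n+a}}\int_{\pa B_r(z)}u^2|y|^a,\qquad N(r,u,z):=\frac{r\int_{B_r(z)}|\nabla u|^2|y|^a}{\int_{\pa B_r(z)}u^2|y|^a}.
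\]
Then $H>0$, $rH'=2NH$, and $N$ is non-decreasing in $r$. It is constant only if $u$ is homogeneous about $z$. Blow-ups are non-zero homogeneous solutions, and $2$-homogeneous solutions are $a$-harmonic polynomials.
\item (\cite[Theorem 1.1]{FoSp18}.) If $\varphi\equiv0$, then $\Gamma(u)$ has locally finite $\mathcal H^{n-1}$ measure.
\item (\cite{CS07}, \cite[Section 2]{CSS08}.) Let $h$ be even and $a$-harmonic in $B_1$. Iterating the gradient estimate gives $|\pa_x^\gamma h|\le C^{|\gamma|+1}|\gamma|!\,\|h\|_{L^2(B_1,|y|^a)}$ in $B_{1/2}$. If $h$ vanishes to infinite order at $0$, then $h\equiv0$. An entire such function with polynomial growth is a polynomial, and is determined by its trace.
\end{enumerate}

We also use the comparison principle in the following form. Let $u$ and $u'$ be solutions in $B$, continuous in $\overline B$, with obstacles $\varphi$ and $\varphi'$. If $\Theta$ is even and super $a$-harmonic, then
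\begin{equation}\label{eq.comp}
|\varphi-\varphi'|\le\Theta\text{ on }B\cap\{y=0\}\ \text{ and }\ |u-u'|\le\Theta\text{ on }\pa B\quad\Longrightarrow\quad|u-u'|\le\Theta\text{ in }B.
\end{equation}
Indeed, $u+\Theta$ is a supersolution that lies above $\varphi'$, and $u'+\Theta$ is one that lies above $\varphi$.

Finally, we recall some potential theory (see \cite[Chapters 5, 6, and 10]{AH96}). Functions in the Hilbert space $\dot H^s=\dot H^s(\R^n)$ are defined quasi-everywhere (q.e.). A function that vanishes a.e.\ in an open set vanishes q.e.\ there. For $F\subset\R^n$ closed, the functions that vanish q.e.\ on $F$ form the closure of $C_c^\infty(\R^n\setminus F)$. We let $\Pi_F$ be the projection onto the orthogonal complement of this subspace. So $\Pi_Ff$ is characterized by
\begin{equation}\label{eq.proj}
\Pi_Ff=f\ \text{ q.e.\ on }F\qquad\text{and}\qquad(-\Delta)^s\Pi_Ff=0\ \text{ in }\R^n\setminus F.
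\end{equation}
As $2s\le1$, sets of locally finite $\mathcal H^{n-1}$ measure have zero capacity.

\subsection{The Flux}

It is convenient to enlarge the degenerate set. We define
\[
\mathcal Z(u):=\{X_\circ\in\{y=0\}:\ u(x,y)-\varphi(x)=O(|X-X_\circ|^2)\},
\]
so that $\Deg(u)\subset\mathcal Z(u)$ by (F2).

\begin{lemma}\label{lem.flux}
If $x_\circ\in\mathcal Z(u)$, then $g_u(x)=o(|x-x_\circ|^{2-2s})$ as $x\to x_\circ$.
\end{lemma}

\begin{proof}
Assume that $x_\circ=0$, and let $P$ be the second order Taylor polynomial of $\varphi$ at $0$. The functions $u_r(X):=r^{-2}(u-\Ext_a(P))(rX)$ are solutions, their obstacles tend to zero in $C^3_{\rm loc}$, and $|u_r|\le C|X|^2$ in $B_{c/r}$. Let $u_0$ be any limit of $u_r$ as $r\downarrow0$. It is a global solution with zero obstacle, and $|u_0|\le C|X|^2$.

If $u_0\not\equiv0$, this bound forces its frequency to be at least $2$ at $r=0^+$ and at most $2$ at $r=\infty$. By (F3), $u_0$ is an $a$-harmonic polynomial. So its flux vanishes in either case. By (F1), $r^{2s-2}g_u(r\,\cdot\,)\to0$ locally uniformly.
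\end{proof}

\begin{lemma}\label{lem.qe}
Let $V\not\equiv0$ be a solution in $\R^{n+1}$ with zero obstacle. If $f\in\dot H^s$ vanishes a.e.\ in $\{g_V>0\}$, then $f$ vanishes q.e.\ on $\Lambda(V)$.
\end{lemma}

\begin{proof}
Suppose that $\Lambda(V)\cap\{g_V=0\}$ has a point of Lebesgue density one. By (F1), a blow-up of $V$ at that point has zero trace and zero flux. By (F5) it vanishes identically, contradicting (F3). Hence $g_V>0$ a.e.\ in $\Lambda(V)$, and $f=0$ q.e.\ in the interior of $\Lambda(V)$. The rest of $\Lambda(V)$ is $\Gamma(V)$, which has zero capacity by (F4).
\end{proof}

\subsection{Counting Boundary Data}

Although solutions are not smooth, there are about as few of them as there are bounded analytic functions.

\begin{lemma}\label{lem.entropy}
Fix $\varphi_\circ\in C^\infty(\R^n)$ and $M\ge1$. Let $\mathscr U$ be the set of solutions $u$ in $B_4$ such that $|u|\le M$ and the obstacle of $u$ equals $\varphi_\circ$ outside $B_2^*$. For each $\vep\in(0,\frac12)$, we can split $\mathscr U$ into at most $\exp(C|\log\vep|^{n+2})$ classes so that
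\[
|u-u'|\le\vep\quad\text{on }\pa B_3
\]
whenever $u$ and $u'$ are in the same class. The constant $C$ depends only on $n$, $a$, and $M$.
\end{lemma}

\begin{proof}
If $u,u'\in\mathscr U$, then $|u-u'|$ is sub $a$-harmonic in $B_4\setminus\overline{B_2}$. Indeed, where $u>u'$ the function $u$ does not touch the obstacle, and so $L_a(u-u')\ge0$.

Let $k:=\lceil\log_2(2M/\vep)\rceil$ and $d:=\frac1{4k}$, and set
\[
A_t:=\{X:\ ||X|-3|\le\tfrac12(1-t/k)\}\quad\text{for }0\le t\le k.
\]
Suppose that a subset of $\mathscr U$ has diameter at most $D$ in $L^\infty(A_i)$, for an integer $i<k$. We claim that it splits into at most $\exp(Ck^{n+1})$ subsets of diameter at most $D/2$ in $L^\infty(A_{i+1})$. Applying the claim $k$ times proves the lemma.

Fix an element $u_*$ of the subset, and let $\tau>0$ be small. Take a $\tau^2d$-net of $A':=A_{i+1/2}\cap\{|y|\ge\tau d\}$ with at most $C_\tau k^{n+1}$ points. Classify $u$ by the values of $u-u_*$ on the net, up to an error $\tau D$. This produces at most $\exp(C_\tau k^{n+1})$ subsets.

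Let $u$ and $u'$ be in the same subset. Interior estimates away from the thin space give $|\nabla(u-u')|\le CD/(\tau d)$ within distance $\tau^2d$ of $A'$. Hence $|u-u'|\le C\tau D$ in $A'$. For $X\in A_{i+1}$, we have $B_d(X)\subset A_{i+1/2}$, and the slab $\{|y|<\tau d\}$ carries at most a fraction $C\tau$ of the weighted measure of this ball. The $L^2$--$L^\infty$ estimate for subsolutions (see \cite{FKS82}) yields $|u-u'|(X)\le C\tau^{1/2}D$. We conclude by fixing $\tau$ small, depending on $n$ and $a$.
\end{proof}

\section{Weighted Positivity}\label{sec.pos}

Throughout this section, $m\ge2$ is an integer, and
\[
\omega_m(x):=|x|^{-(2m+n-1)},\qquad\lambda_m:=m-\tfrac12+s\in(m-1,m].
\]
Constants $c$ and $C$ depend only on $n$ and $s$, while $C_m$ may also depend on $m$. We define
\[
K_m(x,z):=K(x-z)-\sum_{|\gamma|<m}\pa^\gamma K(-z)\frac{x^\gamma}{\gamma!},\qquad I_m\sigma(x):=\int_{\R^n}K_m(x,z)\sigma(z)\d z.
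\]
By Taylor's theorem and homogeneity,
\begin{equation}\label{eq.Km}
|K_m(x,z)|\le
\begin{cases}
C_m|x|^m|z|^{-\beta-m}&\text{if }|z|\ge2|x|\\
K(x-z)+C_m|x|^{m-1}|z|^{-\beta-m+1}&\text{if }|z|\le2|x|.
\end{cases}
\end{equation}
Consequently,
\begin{equation}\label{eq.Kmint}
\int_{\R^n}|K_m(x,z)|\,|z|^{\lambda-2s}\d z\le C_{m,\lambda}|x|^\lambda\quad\text{for }m-1<\lambda<m.
\end{equation}

\subsection{The Symbol}

The operator $I_m$ is diagonalized by powers of $|x|$ and spherical harmonics. In this subsection $\Gamma$ is Euler's function. For $k\in\{0,1,2,\dots\}$, set
\[
G(z):=\frac{\Gamma(z+\frac s2)}{\Gamma(z-\frac s2)},\qquad b_k(\lambda):=\frac{4^{-s}}{G\big(\frac{k+\lambda+n-s}2\big)\,G\big(\frac{k-\lambda+s}2\big)}.
\]

\begin{lemma}\label{lem.symbol}
Let $Y$ be a spherical harmonic of degree $k$, extended $0$-homogeneously, and let $\sigma_\lambda:=|x|^{\lambda-2s}Y$. If $m-1<\re\lambda<m$, then $I_m\sigma_\lambda=b_k(\lambda)|x|^\lambda Y$.
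\end{lemma}

\begin{proof}
For $-\beta<\re\lambda<0$, the identity $I\sigma_\lambda=b_k(\lambda)|x|^\lambda Y$ is classical (see, e.g., \cite{DKK17}). Fix $x\ne0$, let $P_j:=\sum_{|\gamma|=j}\frac{x^\gamma}{\gamma!}\int_{\mathbb S^{n-1}}\pa^\gamma K(-e)Y(e)\d e$, and consider
\[
\int_{\{|z|<1\}}K(x-z)\sigma_\lambda(z)\d z+\int_{\{|z|>1\}}K_m(x,z)\sigma_\lambda(z)\d z-\sum_{j<m}\frac{P_j}{\lambda-j}.
\]
This function of $\lambda$ is meromorphic in $\{-\beta<\re\lambda<m\}$. Integrating the Taylor terms in polar coordinates, we see that it equals $I\sigma_\lambda(x)$ if $\re\lambda<0$, and $I_m\sigma_\lambda(x)$ if $\re\lambda>m-1$. The lemma follows by analytic continuation.
\end{proof}

The next computation is the key to this work.

\begin{lemma}\label{lem.realpart}
For all $k\ge0$ and $\xi\in\R\setminus\{0\}$,
\begin{equation}\label{eq.realpart}
\re b_k(\lambda_m+i\xi)\ge\frac{c\,\xi^2}{(m+k+|\xi|)^4}.
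\end{equation}
The function $b_k$ has a pole on the line $\{\re\lambda=\lambda_m\}$ only if $s=\frac12$ and $m-k\in\{0,2,4,\dots\}$. In that case, $b_k(\lambda)-\frac{\rho_k}{m-\lambda}$ is holomorphic near the line, for some $\rho_k\ge c/m$.
\end{lemma}

\begin{proof}
Let $z=p+i\eta$ with $p\ge\frac34$ and $\eta>0$. From the series for $\Gamma'/\Gamma$,
\[
\arg G(z)=\int_{-s/2}^{s/2}\sum_{l=0}^\infty\frac{\eta}{(p+t+l)^2+\eta^2}\d t.
\]
Here $p+t\ge\frac12$, and $\sum_{l\ge0}\frac{\eta}{(l+1/2)^2+\eta^2}=\frac\pi2\tanh\pi\eta$. Together with Stirling's formula, this gives
\begin{equation}\label{eq.argG}
\frac{s\,\eta}{(p+1)^2+\eta^2}\le\arg G(z)\le\frac{\pi s}2\qquad\text{and}\qquad|G(z)|\le C|z|^s.
\end{equation}

By conjugation, we may assume that $\xi>0$. Set $\mu:=m+k+\xi$. We have $b_k(\lambda_m+i\xi)=4^{-s}/(G(z_1)G(z_2))$, where
\[
z_1:=\tfrac12\big(k+m+n-\tfrac12+i\xi\big),\qquad z_2:=\tfrac12\big(k-m+\tfrac12-i\xi\big).
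\]

\smallskip\noindent{\bf Case 1: $k>m$.} Then \eqref{eq.argG} applies to $z_1$ and $\bar z_2$. Hence $|\arg b_k|\le\pi/4$ and $|b_k|\ge c/\mu$, which implies \eqref{eq.realpart}.

\smallskip\noindent{\bf Case 2: $k\le m$.} Now \eqref{eq.argG} applies to $z_1$ and $1-z_2$. By the reflection formula,
\[
G(z_2)=S\,G(1-z_2)\quad\text{with}\quad S:=\frac{\sin\pi(z_2-\frac s2)}{\sin\pi(z_2+\frac s2)}=\frac{\cos(\pi s+i\pi\xi)-\cos(2\pi\re z_2)}{2|\sin\pi(z_2+\frac s2)|^2}.
\]
The choice of $\lambda_m$ makes $\cos(2\pi\re z_2)$ vanish. So $S$ is a positive multiple of
\[
\cos(\pi s)\cosh(\pi\xi)-i\sin(\pi s)\sinh(\pi\xi).
\]
Thus $-\pi s\le\arg S\le0$, and $\arg S=-\pi/2$ when $s=\frac12$. Moreover, $|S|\le\coth(\pi\xi/2)$, so that $|b_k|\ge c\,\xi/\mu^2$.

Let $A:=\arg G(z_1)+\arg G(1-z_2)$. By \eqref{eq.argG}, $c\,\xi/\mu^2\le A\le\pi s$. Also,
\[
\re b_k=|b_k|\cos(A+\arg S).
\]
If $s<\frac12$, the cosine is at least $\cos\pi s>0$. If $s=\frac12$, it equals $\sin A\ge c\,\xi/\mu^2$. This proves \eqref{eq.realpart}.

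\smallskip
A pole on the line can only come from a zero of $S$, which requires $s=\frac12$ and $\xi=0$. For $s=\frac12$ and general $\lambda$, the same factorization holds with $S=\tan\frac\pi2(k-\lambda)$. This vanishes at $\lambda=m$ exactly when $m-k$ is even. Then $\rho_k=1/(\pi G(z_1)G(1-z_2))$, evaluated at $\xi=0$, and so $\rho_k\ge c/m$.
\end{proof}

\subsection{The Inequality}

For $\sigma\in L^2$ with compact support in $\R^n\setminus\{0\}$, and for $\psi\in C^2(B_5^*\setminus\{0\})$, define
\[
Q_m(\sigma):=\int_{\R^n}\omega_m\,\sigma\,I_m\sigma,\qquad[\psi]_m:=\sup_{0<|x|<5}\ \sum_{i=0}^2|x|^{i-m-2s}|\nabla^i\psi(x)|.
\]

\begin{proposition}\label{prop.pos}
We have $Q_m(\sigma)\ge0$. If $\sigma$ is supported in $\overline{B_4^*}$, then
\begin{equation}\label{eq.dual}
\bigg|\int\omega_m(q+\psi)\sigma\bigg|\le C^m\big(\|q\|_{L^\infty(B_1^*)}+[\psi]_m\big)\,Q_m(\sigma)^{1/2}
\end{equation}
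for every $\psi$ and every $m$-homogeneous polynomial $q$.
\end{proposition}

\begin{proof}
For $(t,e)\in\R\times\mathbb S^{n-1}$ and a function $f$, set
\[
\tilde\sigma(t,e):=\exp(-(\lambda_m-2s)t)\,\sigma(\exp(t)e),\qquad f^\sharp(t,e):=\exp(-\lambda_mt)\,f(\exp(t)e).
\]
Then $\int\omega_mf\sigma=\iint f^\sharp\tilde\sigma\d t\d e$. On any fixed annulus, $Q_m$ is continuous in $L^2$. So we may assume that $\tilde\sigma$ is smooth, compactly supported, and involves finitely many spherical harmonics. Let $\hat\sigma_k(\xi)\in L^2(\mathbb S^{n-1})$ be the unitary Fourier transform in $t$ of its component of degree $k$. Define $\hat\sigma_k^\vep$ in the same way from $\exp(\vep t)\tilde\sigma$.

For small $\vep>0$, Fourier inversion writes $\sigma$ as a superposition of the functions in Lemma~\ref{lem.symbol}, with $\re\lambda=\lambda_m-\vep$. By \eqref{eq.Kmint} and Plancherel's theorem,
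\[
\int|x|^{2\vep}\omega_m\,\sigma\,I_m\sigma=\sum_k\int_\R\re b_k(\lambda_m-\vep+i\xi)\,\|\hat\sigma_k^\vep(\xi)\|^2\d\xi.
\]
Let $\vep\downarrow0$. The functions $\hat\sigma_k^\vep$ converge in the Schwartz class, the symbols grow at most polynomially, and $\re\frac1{\vep-i\xi}\to\pi\delta_0$. By Lemma~\ref{lem.realpart},
\begin{equation}\label{eq.coercive}
Q_m(\sigma)\ge c\sum_k\int_\R\frac{\xi^2\,\|\hat\sigma_k(\xi)\|^2}{(m+k+|\xi|)^4}\d\xi+\frac cm\sum_{k\le m,\ m-k\text{ even}}\|\hat\sigma_k(0)\|^2,
\end{equation}
where the second sum is present only if $s=\frac12$. In particular, $Q_m(\sigma)\ge0$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq.dtPsi}
\bigg|\iint\pa_t\Psi\,\tilde\sigma\bigg|\le Cm^2\|\Psi\|_{H^2(\R\times\mathbb S^{n-1})}\,Q_m(\sigma)^{1/2}.
\end{equation}

Now let $\sigma$ be supported in $\overline{B_4^*}$. The function $\psi^\sharp$ and its derivatives up to order two are bounded by $Cm^2[\psi]_m\exp(t/2)$ for $t<\log5$. Let $\Psi$ be $\int_{-\infty}^t\psi^\sharp$ times a cutoff in $t$ that equals $1$ for $t\le\log4$ and $0$ for $t\ge\log\frac92$. Then \eqref{eq.dtPsi} bounds the term with $\psi$ in \eqref{eq.dual}.

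For the term with $q$, notice that $q^\sharp=\exp((\frac12-s)t)\,q(e)$, and that $q(e)$ is a sum of spherical harmonics of degrees $k\le m$ with $m-k$ even. If $s<\frac12$, then $q^\sharp$ decays exponentially as $t\to-\infty$, and we argue as for $\psi$. If $s=\frac12$, then $\iint q^\sharp\tilde\sigma=\sqrt{2\pi}\sum_k\langle q,\hat\sigma_k(0)\rangle$, and we use the second sum in \eqref{eq.coercive}.
\end{proof}

\subsection{Functions with a Sign Condition}

We now combine Proposition~\ref{prop.pos} with \eqref{eq.sign}. Fix $\zeta\in C_c^\infty(B_{1/4}^*)$ with $\zeta\equiv1$ in $B_{1/8}^*$.

\begin{proposition}\label{prop.cone}
Let $\sigma\in L^\infty(\R^n)$ be supported in $\overline{B_4^*}$, and let $h$ be continuous in $\overline{B_4^*}$ and of class $C^{m+1}$ in $\overline{B_{1/4}^*}$. Suppose that $W:=h+I\sigma$ satisfies $W\sigma\le0$, and that
\[
W(x)=o(|x|^{m-1})\quad\text{and}\quad\sigma(x)=o(|x|^{m-\frac12-s})\quad\text{as }x\to0.
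\]
Let $P$ be the Taylor polynomial of $h$ of degree $m-1$ at $0$, and set
\[
\mathcal E:=\mathcal E_1^2+\mathcal E_2,\qquad\mathcal E_1:=\max_{m\le|\gamma|\le m+1}\frac{\|\pa^\gamma h\|_{L^\infty(B_{1/4}^*)}}{|\gamma|!},\qquad\mathcal E_2:=\bigg|\int(1-\zeta)\,\omega_m(h-P)\,\sigma\bigg|.
\]
Then
\begin{equation}\label{eq.cone}
\bigg|\int\omega_m\psi\,\sigma\bigg|^2\le C^m[\psi]_m^2\,\mathcal E\quad\text{whenever }[\psi]_m<\infty,
\end{equation}
and the coefficients of $P$ are bounded by $C_m\mathcal E^{1/2}$.
\end{proposition}

\begin{proof}
Observe that $m-\frac12-s=\lambda_m-2s$. So the moments $\int\pa^\gamma K(-z)\sigma(z)\d z$ converge for $|\gamma|<m$, and $I_m\sigma=o(|x|^{m-1})$ by \eqref{eq.Kmint}. Since $W=o(|x|^{m-1})$, we deduce that
\begin{equation}\label{eq.moments}
P(x)=-\sum_{|\gamma|<m}\frac{x^\gamma}{\gamma!}\int\pa^\gamma K(-z)\sigma(z)\d z\qquad\text{and}\qquad W=h-P+I_m\sigma.
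\end{equation}

Let $\sigma_\vep:=\sigma\mathbf 1_{\{|x|>\vep\}}$, with $\vep<\frac18$. From $\int\omega_mW\sigma_\vep\le0$, we get
\[
Q_m(\sigma_\vep)\le-\int\omega_m(h-P)\sigma_\vep-\int\omega_m\,\sigma_\vep\,I_m(\sigma-\sigma_\vep).
\]
The last integral is bounded by
\[
o(1)\int_{\{|x|>\vep\}}\int_{\{|z|<\vep\}}\omega_m(x)\,|K_m(x,z)|\,(|x||z|)^{\lambda_m-2s}\d z\d x.
\]
The double integral does not depend on $\vep$, by scaling. It is finite by \eqref{eq.Km}, because $m-1<\lambda_m<m+2s$.

Next, let $q$ be the term of degree $m$ in the Taylor expansion of $h$. Then $\zeta(h-P)=q+\psi_0$, where $\psi_0:=\zeta(h-P-q)-(1-\zeta)q$. As $2s\le1$, Taylor's theorem gives $\|q\|_{L^\infty(B_1^*)}+[\psi_0]_m\le C^m\mathcal E_1$. By \eqref{eq.dual},
\[
Q_m(\sigma_\vep)\le C^m\mathcal E_1\,Q_m(\sigma_\vep)^{1/2}+\mathcal E_2+o(1).
\]
Hence $\limsup_{\vep\downarrow0}Q_m(\sigma_\vep)\le C^m\mathcal E$. If $[\psi]_m<\infty$, then $\omega_m\psi\sigma$ is integrable, and a second application of \eqref{eq.dual} to $\sigma_\vep$ proves \eqref{eq.cone}.

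Finally, for $|\gamma|<m$, the function $\psi(z)=\pa^\gamma K(-z)/\omega_m(z)$ is homogeneous of degree $2m-1+2s-|\gamma|\ge m+2s$. So $[\psi]_m\le C_m$, and the bound on $P$ follows from \eqref{eq.cone} and \eqref{eq.moments}.
\end{proof}

\section{Transversality at a Degenerate Point}\label{sec.trans}

In this section, we find $n+1$ perturbations of the obstacle, no combination of which preserves a degenerate point. They depend only on the shape $V$ of the solution at unit scale. The smaller scales, about which we know nothing, are handled by Proposition~\ref{prop.cone}.

\begin{proposition}\label{prop.trans}
Let $V\not\equiv0$ be a solution in $\R^{n+1}$ with zero obstacle. There exist a linear map $E:\Aff\to C_c^\infty(\R^n)$ and constants $A,\tau>0$ such that $|E\ell|\le A|\ell|\bar K$ on $\R^n$, and such that the following holds.

Let $v$ and $v'$ be solutions in $B_{1/\tau}$ with obstacles $\phi$ and $\phi'$, and let $\ell\in\Aff$. Assume that
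\begin{enumerate}[(i)]
\item $|v-V|\le\tau$ and $|v'-V|\le\tau$ in $B_{1/\tau}$, and $\phi$ and $\phi'$ have norm at most $\tau$ in $C^3(B^*_{1/\tau})$;
\item $\|\phi'-\phi-E\ell\|_{C^3(B^*_{1/\tau})}\le\tau|\ell|$, and $|v'-v|\le|\ell|(A\bar K+\tau)$ in $B_{1/\tau}$;
\item $\mathcal Z(v)\cap\mathcal Z(v')\cap\overline{B^*_{1/4}}\ne\emptyset$.
\end{enumerate}
Then $\ell=0$.
\end{proposition}

\begin{proof}
Set $\Lambda:=\Lambda(V)$. Fix $\chi\in C_c^\infty(B_3^*)$ with $\chi\equiv1$ in $B_2^*$, and $\chi_1\in C_c^\infty(B_1^*)$ with $\chi_1\equiv1$ in $B_{3/4}^*$. We divide the proof into four steps.

\smallskip\noindent{\bf Step 1: A closed inequality.}
Let $p\in\overline{B_{1/4}^*}$ and $h\in H^s(B_4^*)\cap C^3(\overline{B_{1/2}^*})$, and let $\sigma\in\dot H^{-s}$ be supported in $\overline{B_3^*}$. Denote by $T_ph\in\Aff$ the first order Taylor polynomial of $h$ at $p$, and set
\[
\mathcal E_p(h,\sigma):=\|D^2h\|^2_{C^1(B_{1/2}^*)}+\Big|\big\langle\sigma,\,((1-\zeta)\omega_2)(\,\cdot-p)\,(h-T_ph)\big\rangle\Big|.
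\]
Both $T_ph$ and $\mathcal E_p(h,\sigma)$ are continuous in $(p,h,\sigma)$ for the norms of these spaces. If $h$ and $\sigma$ satisfy the hypotheses of Proposition~\ref{prop.cone} with $m=2$ and the origin moved to $p$, then
\begin{equation}\label{eq.closed}
|T_ph|^2\le C_\circ\,\mathcal E_p(h,\sigma),
\end{equation}
where $C_\circ$ depends only on $n$ and $s$.

\smallskip\noindent{\bf Step 2: The choice of $E$.}
For $\theta\in\dot H^s$, define
\[
\sigma[\theta]:=\chi\,(-\Delta)^s\Pi_\Lambda\theta\qquad\text{and}\qquad h[\theta]:=\Pi_\Lambda\theta-\theta-I\sigma[\theta].
\]
These are continuous linear maps into $\dot H^{-s}$ and $\dot H^s$. Also, $h[\theta]+\theta$ is the trace of a function that is $a$-harmonic in $B_2$. So it depends continuously on $\theta$ in $C^3(\overline{B_{1/2}^*})$.

Let $F:=\Lambda\cap\overline{B_1^*}$. For $\ell\in\Aff$, set
\[
f_\ell:=\Pi_F(\chi\ell)\qquad\text{and}\qquad\theta_\ell:=\chi_1\ell+(1-\chi_1)f_\ell.
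\]
The function $\theta_\ell-f_\ell=\chi_1(\ell-f_\ell)$ vanishes q.e.\ on $\Lambda$, and $(-\Delta)^sf_\ell$ is supported in $F\subset\Lambda$. By \eqref{eq.proj}, $\Pi_\Lambda\theta_\ell=f_\ell$. Therefore,
\[
\sigma[\theta_\ell]=(-\Delta)^sf_\ell,\qquad h[\theta_\ell]=-\theta_\ell,\qquad T_ph[\theta_\ell]=-\ell.
\]
Moreover, $h[\theta_\ell]-T_ph[\theta_\ell]=(1-\chi_1)(\ell-f_\ell)$ vanishes in $B_{3/4}^*$ and q.e.\ on $F$. Since $f_\ell$ is orthogonal to the functions that vanish q.e.\ on $F$, we find that $\mathcal E_p(h[\theta_\ell],\sigma[\theta_\ell])=0$.

For $\ell$ in a basis of $\Aff$, approximate $f_\ell$ in $\dot H^s$ by $\tilde f_\ell\in C_c^\infty(\R^n)$. Extend linearly, and define $E\ell:=\chi_1\ell+(1-\chi_1)\tilde f_\ell$. Then $E\ell=\theta_\ell$ in $B_{3/4}^*$. By continuity, and compactness in $p$ and in $\{|\ell|=1\}$, a fine enough approximation gives
\begin{equation}\label{eq.violated}
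|T_ph[E\ell]|^2>C_\circ\,\mathcal E_p(h[E\ell],\sigma[E\ell])\quad\text{for all }\ell\ne0\text{ and }p\in\overline{B_{1/4}^*}.
\end{equation}
We fix this $E$, and then $A$ such that $|E\ell|\le A|\ell|\bar K$.

\smallskip\noindent{\bf Step 3: Linearization.}
Suppose that no $\tau$ works. Then there are $\tau_i\downarrow0$ and corresponding $v_i,v_i',\phi_i,\phi_i'$ and $\ell_i\ne0$, with points $p_i$ as in (iii). Set
\[
w_i:=\frac{v_i'-v_i}{|\ell_i|},\qquad\theta_i:=\frac{\phi_i'-\phi_i}{|\ell_i|},\qquad\sigma_i:=\frac{g_{v_i'}-g_{v_i}}{|\ell_i|}.
\]
Up to a subsequence, $p_i\to p$, $\ell_i/|\ell_i|\to\ell\ne0$, and $\theta_i\to\theta:=E\ell$ in $C^3_{\rm loc}$. As in \eqref{eq.sign}, $(w_i-\theta_i)\sigma_i\le0$ on the thin space. Extending $\theta_i$ as a constant in $y$, this gives
\begin{equation}\label{eq.energy}
\int\nabla w_i\cdot\nabla\big(\eta^2(w_i-\theta_i)\big)|y|^a\le0\quad\text{for }\eta\in C_c^\infty(B_{1/\tau_i}).
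\end{equation}
By (ii) and \eqref{eq.energy}, $w_i$ is bounded in $W^{1,2}_{\rm loc}(\R^{n+1},|y|^a)$. Up to a subsequence, it converges weakly to some $w$, while $w_i$ and its trace converge strongly in $L^2_{\rm loc}$. We have $|w|\le A\bar K$. For $R$ large, \eqref{eq.energy} yields
\[
\int_{B_{2R}\setminus B_R}|\nabla w|^2|y|^a\le\frac C{R^2}\int_{B_{4R}\setminus B_{R/2}}w^2|y|^a\le CR^{-\beta}.
\]
So $w$ has finite energy and decays, and it is the $a$-harmonic extension of its trace, which lies in $\dot H^s$.

By (i) and (F1), $v_i$ and $v_i'$ converge to $V$, and their fluxes converge to $g_V$, locally uniformly. On a compact subset of $\R^n\setminus\Lambda$, neither solution touches its obstacle for large $i$, so $\sigma_i=0$ there. On a compact subset of $\{g_V>0\}$, both do, so $w_i=\theta_i$ there. Hence $(-\Delta)^sw(\cdot,0)=0$ outside $\Lambda$, and $w=\theta$ a.e.\ in $\{g_V>0\}$. By Lemma~\ref{lem.qe} and \eqref{eq.proj},
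\[
w(\cdot,0)=\Pi_\Lambda\theta.
\]

\smallskip\noindent{\bf Step 4: Conclusion.}
The trace of $\eta^2(w-\theta)$ vanishes q.e.\ on $\Lambda$. Thus $w$ and $\theta$ satisfy \eqref{eq.energy} with equality. All terms of \eqref{eq.energy} other than $\int\eta^2|\nabla w_i|^2|y|^a$ pass to the limit, so
\[
\limsup_{i\to\infty}\int\eta^2|\nabla w_i|^2|y|^a\le\int\eta^2|\nabla w|^2|y|^a.
\]
That is, $w_i\to w$ strongly in $W^{1,2}_{\rm loc}(\R^{n+1},|y|^a)$. It follows that $\chi\sigma_i\to\sigma[\theta]$ in $\dot H^{-s}$, and that
\[
h_i:=w_i(\cdot,0)-\theta_i-I(\chi\sigma_i)\to h[\theta]\quad\text{in }H^s(B_4^*).
\]
The convergence also holds in $C^3(\overline{B_{1/2}^*})$, because $w_i-K*(\chi\sigma_i)$ is $a$-harmonic in $B_2$.

By (iii), $h_i+I(\chi\sigma_i)=w_i-\theta_i=O(|x-p_i|^2)$ on the thin space. By Lemma~\ref{lem.flux}, $\sigma_i=o(|x-p_i|^{2-2s})$, and $2-2s\ge\frac32-s$. No uniformity in $i$ is needed in these two bounds. So $(p_i,h_i,\chi\sigma_i)$ satisfies \eqref{eq.closed}. Letting $i\to\infty$, we contradict \eqref{eq.violated}.
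\end{proof}

\section{The Main Results}\label{sec.main}

For $r\in(0,\frac13)$, set $L(r):=\lfloor|\log r|^{n+2}\rfloor$. We say that a set is \emph{$r$-sparse} if it does not contain $L(r)$ points at mutual distances at least $r$. An $r$-sparse set is covered by $L(r)$ balls of radius $r$. The next proposition is the density statement behind Theorem~\ref{thm.main}.

\begin{proposition}\label{prop.dense}
Let $M\ge3$, and let $\mathcal O\subset C^\infty(\R^n)$ be open and non-empty. There exist $\varphi\in\mathcal O$ and $r\in(0,1/M)$ such that $\mathcal Z(u)\cap\overline{B_1^*}$ is $r$-sparse for every solution $u$ in $B_4$ with obstacle $\varphi$ and $|u|\le M$.
\end{proposition}

\begin{proof}
We divide the proof into five steps. A small scale $\rho>0$ is chosen last, and no constant depends on it.

\smallskip\noindent{\bf Step 1: An analytic obstacle with bounded frequency.}
Take a polynomial $P\in\mathcal O$. There is $k\in\N$ such that $\mathcal O$ contains all smooth functions close enough to $P$ in $C^k(\R^n)$. For large $t$, consider
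\[
\varphi_\circ:=P+t^{-k-1}\cos(tx_1),\qquad\Phi_\circ:=\Ext_a(\varphi_\circ)=\Ext_a(P)+t^{-k-1}\cos(tx_1)\,\Upsilon(ty).
\]
Here $\Upsilon$ is the even entire solution of $\Upsilon''+\frac ay\Upsilon'=\Upsilon$ with $\Upsilon(0)=1$. Its even Taylor coefficients are all positive, so it grows faster than any power. We fix $t$ so large that $\Phi_\circ(0,1)\ge M+2$, and that $\mathcal O$ contains all smooth functions close enough to $\varphi_\circ$ in $C^k(\R^n)$.

Let $\mathscr V$ be the set of solutions $V$ in $B_3$ with zero obstacle such that $|V+\Phi_\circ|\le M+1$. It is compact by (F1), and $V(0,1)\le-1$ for all $V\in\mathscr V$. By (F3), there are $\lambda_\circ,c>0$ such that
\begin{equation}\label{eq.freq}
N(\rho,V,z)\le\lambda_\circ\quad\text{and}\quad H(\rho,V,z)^{1/2}\ge c\rho^{\lambda_\circ}\qquad\text{for }V\in\mathscr V,\ z\in B^*_{3/2},\ \rho\le1.
\end{equation}
Set $V_{z,\rho}:=V(z+\rho\,\cdot\,)/H(\rho,V,z)^{1/2}$. As $\rho\downarrow0$, any sequence of these rescalings has a subsequence that converges locally uniformly to an element of
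\[
\mathscr K:=\{\text{global solutions with zero obstacle, }H(1,\cdot,0)=1,\text{ and }N(R,\cdot,0)\le\lambda_\circ\text{ for all }R>0\}.
\]
The set $\mathscr K$ is compact too. Hence there are $V_1,\dots,V_J\in\mathscr K$, with $E_j,A_j,\tau_j$ given by Proposition~\ref{prop.trans}, with the following property. If $\rho$ is small, then for all $V\in\mathscr V$ and $z\in B_{3/2}^*$ there is $j$ such that
\begin{equation}\label{eq.type}
|V_{z,\rho}-V_j|\le\tau_j/2\quad\text{in }B_{1/\tau_j}.
\end{equation}

\smallskip\noindent{\bf Step 2: The perturbations.}
Set
\[
\delta:=\rho^{\lambda_\circ+k+5},\qquad\vep:=(\rho\delta)^{n+2},\qquad r:=\rho^{1/2},\qquad L:=L(r),\qquad Z:=\tfrac{\rho}{8\sqrt n}\,\mathbb Z^n\cap B_{3/2}^*.
\]
Let $\Omega$ be the set of families $\nu=(\nu_{z,j})_{z\in Z,\,1\le j\le J}$ of elements of the unit ball of $\Aff$, with its normalized Lebesgue measure. For $\nu\in\Omega$, define
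\[
\varphi_\nu(x):=\varphi_\circ(x)+\delta\sum_{z\in Z}\sum_{j=1}^J(E_j\nu_{z,j})\Big(\frac{x-z}\rho\Big).
\]
The summands have bounded overlap, so $\|\varphi_\nu-\varphi_\circ\|_{C^l}\le C_l\,\delta\rho^{-l}$ for every $l$. Thus, for small $\rho$, we have $\varphi_\nu\in\mathcal O$, $\|\varphi_\nu-\varphi_\circ\|_{C^4}\le1$, and $\varphi_\nu=\varphi_\circ$ outside $B_2^*$.

We call $\nu$ \emph{bad} if there are a solution $u$ in $B_4$, with obstacle $\varphi_\nu$ and $|u|\le M$, and points $x_1,\dots,x_L\in\mathcal Z(u)\cap\overline{B_1^*}$ at mutual distances at least $r$. It suffices to show that, for small $\rho$, not every $\nu$ is bad.

\smallskip\noindent{\bf Step 3: Labels.}
Split $\overline{B_1^*}$ into at most $C\vep^{-n}$ cells of diameter at most $\vep$. To each cell assign a point $z\in Z$ such that the cell lies in $B^*_{\rho/4}(z)$.

For each bad $\nu$, choose $u$ and $x_1,\dots,x_L$ as above, and let $z_i$ be the point assigned to the cell of $x_i$. For small $\rho$, the points $z_i$ are at mutual distances at least $r/2$. Let $u_\circ$ be the solution in $B_3$ with obstacle $\varphi_\circ$ that equals $u$ on $\pa B_3$. By \eqref{eq.comp},
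\begin{equation}\label{eq.ref}
|u-u_\circ|\le C\delta\quad\text{in }B_3.
\end{equation}
So $V:=u_\circ-\Phi_\circ\in\mathscr V$. Let $j_i$ be an index for which \eqref{eq.type} holds at $z=z_i$.

The \emph{label} of $\nu$ consists of the class of $u$ in Lemma~\ref{lem.entropy}, the cells of $x_1,\dots,x_L$, and the indices $j_1,\dots,j_L$. The number of labels is at most
\begin{equation}\label{eq.labels}
\exp(C|\log\rho|^{n+2})\,(C\vep^{-n})^L.
\end{equation}
Given a label, we call the $L$ coordinates $\nu_{z_i,j_i}$ \emph{active}, and the others \emph{inactive}.

\smallskip\noindent{\bf Step 4: The active coordinates are almost determined.}
Let $\nu$ and $\nu'$ be bad, with the same label, and suppose that each of their inactive coordinates differs by at most $\vep$. We claim that, if $\rho$ is small,
\begin{equation}\label{eq.claim}
|\ell_i|\le\frac\vep{\rho\delta}\quad\text{for all }i,\qquad\text{where}\quad\ell_i:=\nu'_{z_i,j_i}-\nu_{z_i,j_i}.
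\end{equation}
Let $u'$ and $x_i'$ be the solution and the points chosen for $\nu'$. We have
\begin{equation}\label{eq.obstdiff}
\bigg\|\varphi_{\nu'}-\varphi_\nu-\delta\sum_{i=1}^L(E_{j_i}\ell_i)\Big(\frac{\cdot-z_i}\rho\Big)\bigg\|_{C^3}\le C\vep,
\end{equation}
and $|u'-u|\le\vep$ on $\pa B_3$. By \eqref{eq.comp},
\begin{equation}\label{eq.soldiff}
|u'-u|(X)\le C\vep+\delta\sum_{i=1}^LA_{j_i}|\ell_i|\,\bar K\Big(\frac{X-z_i}\rho\Big)\quad\text{in }B_3.
\end{equation}

Take $i$ such that $|\ell_i|$ is largest, and suppose that \eqref{eq.claim} fails, that is, $\vep<\rho\delta|\ell_i|$. Write $z=z_i$, $j=j_i$, $e=x_i'-x_i$, and $\kappa=H(\rho,V,z)^{1/2}$, where $V$ is the function associated with $\nu$ in Step 3. Define
\[
v(X):=\frac{(u-\Phi_\circ)(z+\rho X)}\kappa,\qquad v'(X):=\frac{u'(z+e+\rho X)-\Phi_\circ(z+\rho X)}\kappa,\qquad\ell:=\frac{\delta\ell_i}\kappa.
\]
Then $v$ and $v'$ are solutions in $B_{1/\tau_j}$, with obstacles
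\[
\phi(x)=\frac{(\varphi_\nu-\varphi_\circ)(z+\rho x)}\kappa,\qquad\phi'(x)=\frac{\varphi_{\nu'}(z+e+\rho x)-\varphi_\circ(z+\rho x)}\kappa.
\]
Let us check the hypotheses of Proposition~\ref{prop.trans} for $V_j$.

Since $|e|\le\vep$, translating by $e$ changes $\varphi_{\nu'}$ by at most $C\vep$ in $C^3(B_2^*)$. By (F1), it changes $u'$ by at most $C\vep$ in $B_2$. In $B^*_{\rho/\tau_j}(z)$, only the $i$-th term of the sum in \eqref{eq.obstdiff} is non-zero. In $B_{\rho/\tau_j}(z)$, each of the other terms of the sum in \eqref{eq.soldiff} is at most $C|\ell_i|(\rho/r)^\beta$. As $\vep/\kappa\le\rho|\ell|$, we obtain
\[
\|\phi'-\phi-E_j\ell\|_{C^3(B^*_{1/\tau_j})}\le C\rho|\ell|\qquad\text{and}\qquad|v'-v|\le|\ell|\big(A_j\bar K+C\rho+CL\rho^{\beta/2}\big)\quad\text{in }B_{1/\tau_j}.
\]
Because $L\rho^{\beta/2}\to0$, hypothesis (ii) holds for small $\rho$.

By \eqref{eq.freq}, $\delta/\kappa\le C\rho^5$. So $|\ell|$, $\|\phi\|_{C^3}$, and, by \eqref{eq.ref}, $|v-V_{z,\rho}|$ are at most $C\rho^5$. Together with \eqref{eq.type} and the last display, this gives (i). Finally, the point $(x_i-z)/\rho\in B_{1/4}^*$ belongs to both $\mathcal Z(v)$ and $\mathcal Z(v')$, which is (iii). Hence $\ell=0$, a contradiction. This proves \eqref{eq.claim}.

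\smallskip\noindent{\bf Step 5: Counting.}
Fix a label. Partition the range of each inactive coordinate into finitely many Borel sets of diameter at most $\vep$. By Step 4, over each product of such sets, the active coordinates of the bad $\nu$ with this label lie in a product of $L$ balls of radius $\vep/(\rho\delta)=(\rho\delta)^{n+1}$ in $\Aff\cong\R^{n+1}$. So these $\nu$ are contained in a set of measure at most $(\rho\delta)^{(n+1)^2L}$.

Now $\vep^{-n}(\rho\delta)^{(n+1)^2}=\rho\delta$. By \eqref{eq.labels}, all bad $\nu$ are contained in a set of measure at most
\[
\exp(C|\log\rho|^{n+2})\,(C\rho\delta)^L\le\exp\big(C|\log\rho|^{n+2}-c|\log\rho|^{n+3}\big).
\]
This is less than $1$ for small $\rho$, and the proof is complete.
\end{proof}

We can now prove our two theorems.

\begin{proof}[Proof of Theorem~\ref{thm.main}]
For an integer $M\ge3$, let $\mathscr G_M$ be the set of obstacles $\varphi\in C^\infty(\R^n)$ for which there is $r\in(0,1/M)$ such that $\Deg(u)\cap\overline{B_1^*}$ is $r$-sparse for every solution $u$ in $B_4$ with obstacle $\varphi$ and $|u|\le M$.

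Let $\varphi$ and $r$ be given by Proposition~\ref{prop.dense}. We claim that $\varphi$ is an interior point of $\mathscr G_M$. If not, there are obstacles $\varphi_i\to\varphi$ and corresponding solutions $|u_i|\le M$ such that $\Deg(u_i)\cap\overline{B_1^*}$ contains $L(r)$ points at mutual distances at least $r$. Up to a subsequence, these points converge, and $u_i$ converges to a solution $u$ with obstacle $\varphi$. The bound in (F2) is uniform in $i$, so the limit points belong to $\mathcal Z(u)$. This contradicts the choice of $\varphi$.

Hence each $\mathscr G_M$ has dense interior, and $\mathscr G_\infty:=\bigcap_M\mathscr G_M$ is residual. Let $\varphi\in\mathscr G_\infty$, and let $u$ be a bounded solution in $B_4$ with obstacle $\varphi$. Then $\Deg(u)\cap\overline{B_1^*}$ is covered by $|\log r|^{n+2}$ balls of radius $r$, for a sequence $r\downarrow0$. So it has Hausdorff dimension zero.

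Finally, let $\mathscr G$ be the set of $\varphi$ such that $\varphi(x_\circ+R\,\cdot\,)\in\mathscr G_\infty$ for all $x_\circ\in\mathbb Q^n$ and all rational $R>0$. This set is residual. If $u$ is a solution in $B$ with obstacle in $\mathscr G$, then $\Deg(u)\cap B_R^*(x_\circ)$ has dimension zero whenever $\overline{B_{4R}(x_\circ)}\subset B$. Countably many such sets cover $\Deg(u)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.ucp}]
The function $w:=u-v$ is even in $y$ and analytic in $B\cap\{y>0\}$. So it suffices to show that $w$ vanishes near $X_\circ$, and we may assume that $X_\circ$ lies on the thin space. After translating and rescaling, $X_\circ=0$ and $\overline{B_5}\subset B$. Set
\[
\sigma:=(g_u-g_v)\mathbf 1_{B_4^*}\qquad\text{and}\qquad h:=w(\cdot,0)-I\sigma.
\]

First, $\sigma$ vanishes to infinite order at $0$. Indeed, testing the equation for $w$ against an even bump function in $B_t(x)$, and using (F1), we find that
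\[
|\sigma(x)|\le Ct^\alpha+Ct^{-2s}\sup_{B_t(x)}|w|\quad\text{for }|x|,t\le1.
\]
It is enough to take $t=|x|^k$, with $k$ large.

Thus, by \eqref{eq.sign}, Proposition~\ref{prop.cone} applies for every $m$. The function $h$ is bounded, and it is the trace of an even $a$-harmonic function in $B_4$. By (F5), $\mathcal E\le C_1^m$, with $C_1$ independent of $m$. Given $r<1$ and $\eta\in C_c^\infty(B_r^*\setminus\{0\})$, take $\psi=\eta/\omega_m$ in \eqref{eq.cone}. Since $[\psi]_m\le C_\eta m^2r^m$,
\[
\bigg|\int\eta\,\sigma\bigg|\le C_\eta(C_2r)^m\quad\text{for all }m\ge2,
\]
with $C_2$ independent of $m$, $r$, and $\eta$. Letting $m\to\infty$, we see that $\sigma=0$ in $B_r^*$ if $C_2r<1$. Then $w$ is $a$-harmonic in $B_r$ and vanishes to infinite order at $0$. By (F5), $w\equiv0$ in $B_r$.
\end{proof}

\section{Final Remark: The Case $a<0$}\label{sec.final}

The threshold $a=0$ is the one at which the second blow-ups of \cite{FJ21} change their nature, and we have met it twice. If $s>\frac12$, hypersurfaces of the thin space have positive capacity, and Lemma~\ref{lem.qe} fails. Also, $b_k(\lambda)<0$ for $k<\lambda<k+2s$. These intervals cover $(0,\infty)$ when $s>\frac12$, so no line $\{\re\lambda=\lambda_\circ\}$ with $\lambda_\circ>0$ can play the role it has in Lemma~\ref{lem.realpart}.

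For all $a$, we can still rule out the points of infinite order, which are responsible for the examples in \cite{FR21}.

\begin{proposition}
There is a residual set of obstacles $\varphi\in C^\infty(\R^n)$ such that, for every $a\in(-1,1)$ and every solution $u$, there is no point at which both $u(\cdot,0)-\varphi$ and $g_u$ vanish to infinite order.
\end{proposition}

\begin{proof}
Suppose that $0$ is such a point. Write $u(\cdot,0)=h+I\sigma$, where $\sigma\ge0$ is the restriction of $g_u$ to a small ball and $h$ is analytic near $0$. The bound \eqref{eq.Kmint} holds for all $s$. It shows, as in \eqref{eq.moments}, that $\pa^\gamma\varphi(0)=\pa^\gamma h(0)+\int\pa^\gamma K(-z)\sigma(z)\d z$ for every $\gamma$. Since $\beta>n-2$, we have $\Delta^kK>0$ in $\R^n\setminus\{0\}$. Therefore,
\begin{equation}\label{eq.onesided}
\Delta^k\varphi(0)\ge-C^{k+1}(2k)!\quad\text{for all }k.
\end{equation}

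Let $\mathcal O_j$ be the set of $\varphi$ such that, for each $x\in\overline{B_j^*}$, there is $k\ge j$ with $\Delta^k\varphi(x)<-(3k)!$. This set is open, by compactness. No obstacle in $\bigcap_j\mathcal O_j$ satisfies \eqref{eq.onesided} at any point. It remains to see that $\mathcal O_j$ is dense.

Given a polynomial $P$ and $l\in\N$, let $\varphi=P+t^{-l-1}(\cos tx_1+\cos2tx_1)$, so that $\varphi-P\to0$ in $C^l$ as $t\to\infty$. For $k>j+l+\deg P$,
\[
\Delta^k\varphi=t^{2k-l-1}\alpha_k(tx_1),\quad\text{where}\quad\alpha_k(\vartheta):=(-1)^k\cos\vartheta+(-4)^k\cos2\vartheta.
\]
Fix one such $k$. We have $\alpha_{k+2}+5\alpha_{k+1}+4\alpha_k=0$, and these three functions have no common zero. By periodicity, $\min\{\alpha_k,\alpha_{k+1},\alpha_{k+2}\}\le-c<0$ on $\R$. So $\varphi\in\mathcal O_j$ for large $t$.
\end{proof}

\end{document}
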